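\documentclass[11pt, a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\eo}{\mathrm{eo}}
\newcommand{\EO}{\mathrm{EO}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\FG}{\mathrm{FG}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\VV}{\mathcal{V}}

\newenvironment{proofclaim}[1]{\par\noindent\emph{#1.}}{\hfill$\blacksquare$\par\medskip}

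\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[equation]{Claim}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title{The spectrum $\eo_{p-1}$ exists at every prime\\ and is unique up to homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gorbounov--Hopkins--Mahowald Hopf algebroid has long been expected to compute the homotopy groups of a connective spectrum $\eo_{p-1}$, a height $p-1$ analogue of $\mathrm{ko}$ and $\tmf$. We construct this spectrum at every prime $p\geq 5$ as a homotopy commutative $\E_1$-ring. We also show that its Brown--Peterson homology determines it as an $\E_1$-ring.
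\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}
The Adams--Novikov spectral sequences of $\mathrm{ko}$ at the prime $2$ and of $\tmf$ at the prime $3$ start from the first two members of one family of Hopf algebroids. Fix a prime $p$, put $n=p-1$, and consider the curves
\begin{equation}\label{curve}
y^n=f(x)=x^p+a_1x^{p-1}+\cdots+a_p
\end{equation}
together with the substitutions $x\mapsto x+r$. They are corepresented by the \emph{Gorbounov--Hopkins--Mahowald Hopf algebroid}
\[A=\Z_{(p)}[a_1,\ldots,a_p],\qquad \Gamma=A[r],\qquad |a_i|=2ni,\quad |r|=2n.\]
Gorbounov and Mahowald \cite{GM} split a one-dimensional formal group off the Jacobian of (\ref{curve}), and used it to study the higher real $K$-theory $\EO_{p-1}$ of Hopkins and Miller. In the coordinate $u=x^{-1/n}$ at infinity, this is the formal group law $F$ over $A$ with
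\begin{equation}\label{log}
d\log_F(u)=-\frac{1}{n}\frac{dx}{y}=\left(1+a_1u^n+\cdots+a_pu^{pn}\right)^{-1/n}du.
\end{equation}

One expects $(A,\Gamma)$ to come from a connective spectrum $\eo_{p-1}$ at every prime. Hill describes this conjectural spectrum in \cite[\S8]{Hil07}, and in \cite{Hil08} he works out the homotopy groups that $\eo_4$ must have. These calculations leave open the question that precedes them:
\begin{center}
\emph{Does $\eo_{p-1}$ exist when $p\geq5$?}
\end{center}
We make the question precise by prescribing $\BP$-homology. The substitutions preserve $dx/y$, so they induce strict isomorphisms of formal group laws, and $p$-typicalisation gives a map $(\BP_\ast,\BP_\ast\BP)\to(A,\Gamma)$. It sends the Hazewinkel generator $v_1$ to $-a_1/n$, and hence $t_1$ to $-r/n$. Write
\[\phi\colon\N=[\Spec A/(\G_a\rtimes\G_m)]\to\M_\FG\]
for the associated map to the moduli stack of formal groups.

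\begin{mydef}\label{model}
Let $B$ be the $\BP_\ast\BP$-comodule algebra corresponding to $\phi_\ast\OO_\N$, that is, the ring of $\G_a$-invariants in $A\otimes_{\BP_\ast}\BP_\ast\BP$. A \emph{model for $\eo_{p-1}$} is a connective $p$-local $\E_1$-ring whose $\BP$-homology is isomorphic to $B$ as a comodule algebra.
\end{mydef}

Any model has the expected spectral sequence, for an elementary reason.

\begin{prop}\label{affine}
The map $\phi$ is affine and $B\simeq A[t_2,t_3,\ldots]$. The Adams--Novikov $E_2$-page of a model for $\eo_{p-1}$ is the cohomology of $(A,\Gamma)$.
\end{prop}

Indeed, $\G_a$ acts on $\Spec A[t_1,t_2,\ldots]$ and moves $t_1$ by a unit multiple of $r$, so the locus $t_1=0$ is a slice. This gives the first sentence, and the second is then change of rings. Our main theorem answers the question above.

\begin{theoremalph}\label{tha}
For every prime $p\geq5$ there is a model for $\eo_{p-1}$, and any two models are equivalent as $\E_1$-rings.
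\end{theoremalph}

This spectrum shares several familiar features with $\mathrm{ko}$ and $\tmf$. Let $X$ be the $n$th symmetric power of the cone of $\alpha_1\in\pi_{2n-1}S^0$, split off the $n$th smash power by the symmetrising idempotent. It has one cell in each of the dimensions $0,2n,\ldots,2n^2$.

\begin{theoremalph}\label{thb}
For every prime $p\geq5$, the $\E_1$-ring $\eo_{p-1}$ has the following properties:
\begin{enumerate}
\item It is homotopy commutative;
\item Its $K(n)$-localisation is a finite product of $\E_1$-rings, one of which is a form of $\EO_{p-1}$;
\item There is an isomorphism $\pi_\ast(\eo_{p-1}\otimes X)\simeq\Z_{(p)}[a_1,\ldots,a_{p-1}]$; and
\item Its $p$-completion is an fp spectrum of type $p-1$ in the sense of \cite{MR}.
\end{enumerate}
\end{theoremalph}

In \cite[\S8]{Hil07} the conjectural spectrum is also asked to be an $\E_\infty$-ring. We do \textbf{not} construct such a structure; see Remark~\ref{limits}. To our knowledge, no construction of $\eo_{p-1}$ has appeared for any $p\geq5$, even as a spectrum. The closest work we know is $K(n)$-local: Behrens and Hopkins \cite{BH} ask when higher real $K$-theories occur in topological automorphic forms, and Ray \cite{Ray} studies the Lubin--Tate action at height $p-1$ through curves. At the prime $2$ there are connective higher real $K$-theories of a different origin; see \cite{Car}.

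Our uniqueness statement is modelled on Davies' theorem \cite{Dav} that elliptic cohomology is unique up to homotopy, whose proof follows Behrens' construction of $\tmf$ \cite{Beh}. There, a realisation is examined one chromatic layer at a time, and the rigidity of the top layer is made to control what lies beneath it. Our proof is similar in that it examines the obstruction complex layer by layer. It is an old principle that obstructions vanish when cohomological dimension is small compared with $2p-2$; see \cite{Bou,Ric,Pst}. That principle does not apply directly here, as the curve $y^n=x^p-x$ has an automorphism of order $p$, which makes the cohomological dimension infinite. However, this curve lies in the top layer, where the obstruction complex is zero. The lower layers contribute only in degrees at most $2p-2$, and this is enough for both existence and uniqueness.

\subsection*{Outline}
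In \S\ref{reduction} we deduce Theorems~\ref{tha} and~\ref{thb} from a statement about an $E(n)$-local ring, Theorem~\ref{main}. In \S\ref{bound} we prove a vanishing result for $\Ext$-groups which is used three times afterwards. Theorem~\ref{main} is proved in \S\ref{proofsection}. The one geometric input is that the height strata of $\N$ are smooth, even where the curve (\ref{curve}) is singular, and we postpone this to \S\ref{strata}.

\subsection*{Conventions}
From now on $p\geq5$ and everything is $p$-local. We write $E$ for a Lubin--Tate theory of height $n$. Evenly graded $E_\ast E$-comodules are identified with quasi-coherent sheaves on the open substack $\M_\FG^{\leq n}$ of formal groups of height at most $n$; see \cite{Nau}. Internal degree $2k$ corresponds to twisting by $\omega^k$. We form $\Ext$-groups in derived categories of quasi-coherent sheaves.

An element $(r,\lambda)$ of $\G_a\rtimes\G_m$ acts on the curves by $(x,y)\mapsto(\lambda^nx+r,\lambda^py)$, so the central subgroup $\mu_n$ acts trivially on $A$. A sheaf on an open substack of $\N$ is \emph{sparse} if $\mu_n$ acts trivially on it. For example, the pullback of a $\BP_\ast\BP$-comodule concentrated in degrees divisible by $2n$ is sparse. If $\FF$ and $\GG$ are complexes of sparse sheaves, then $\Ext^\ast(\FF,\GG\otimes\omega^k)$ vanishes unless $n$ divides $k$.

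%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A reduction to finite height}\label{reduction}
Let $\M\subseteq\N$ be the preimage of $\M_\FG^{\leq n}$. For $1\leq h\leq n$, let $\M_h\subseteq\M$ be the locally closed substack on which $p,v_1,\ldots,v_{h-1}$ vanish and $v_h$ is invertible. The following lemma is proved in \S\ref{strata}.

\begin{lemma}\label{smooth}
The stack $\M$ is the complement in $\N$ of the vanishing locus of $(p,a_1,\ldots,a_n)$, and $\phi$ is flat on $\M$. Each $\M_h$ is a smooth Deligne--Mumford stack of dimension $n-h$ over $\F_p$. The point $\xi_0$ given by $f=x^p-x$ over $\F_p$ lies in $\M_n$.
\end{lemma}

In particular, $\M_n$ has finitely many points. For each of them we can write the residual gerbe as $[\Spec\kappa_\xi/G_\xi]$, with $\kappa_\xi$ a finite field and $G_\xi$ a finite group. Let $E_\xi$ be the Lubin--Tate theory of $F$ over $\kappa_\xi$. The group $G_\xi$ acts on it through $\E_\infty$-maps by the Goerss--Hopkins--Miller theorem \cite[\S7]{GH04}. The geometric automorphisms of $\xi_0$ are the pairs $(r,\lambda)$ with $r\in\F_p$ and $\lambda\in\mu_{n^2}$, so we may take
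\[\kappa_{\xi_0}=\F_{p^n},\qquad G=G_{\xi_0}=(C_p\rtimes C_{n^2})\rtimes\Gal(\F_{p^n}/\F_p).\]
Here $C_p\rtimes C_{n^2}$ is a maximal finite subgroup of the Morava stabiliser group, so $\EO=E_{\xi_0}^{hG}$ is a form of $\EO_{p-1}$.

\begin{theorem}\label{main}
There is an $E$-local $\E_1$-ring $R$ with $E_\ast R\simeq E_\ast\otimes_{\BP_\ast}B$ as comodule algebras, and any two such $\E_1$-rings are equivalent. Every such $R$ satisfies the following:
\begin{enumerate}
\item There is an equivalence of $\E_1$-rings $L_{K(n)}R\simeq\prod_\xi E_\xi^{hG_\xi}$;
\item The groups $\pi_iR$ vanish for $-2n^2\leq i\leq-1$; and
\item The multiplication on $R$ is homotopy commutative.
\end{enumerate}
\end{theorem}

\begin{remark}\label{adams}
For $E$-local spectra $Y$ and $Y'$ there is a conditionally convergent Adams spectral sequence
\[\Ext^{s,t}_{E_\ast E}(E_\ast Y,E_\ast Y')\Longrightarrow[\Sigma^{t-s}Y,Y'];\]
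see \cite{PV}. Whenever we use it, the $E_2$-page vanishes above a horizontal line, so it converges strongly.
\end{remark}

We will compute on a finite cover of $\M$. Let $\EE$ be the vector bundle on $\N$ of polynomials in $x$ of degree less than $p$. This is the sheaf of algebras $\OO[x]/(f)$, whose relative spectrum classifies a curve together with a root of $f$. Translating that root to zero identifies this stack with $[\Spec A'/\G_m]$, where $A'=\Z_{(p)}[a_1,\ldots,a_n]$. Restricting to $\M$, we obtain a finite flat map $q\colon\PP\to\M$ with $q_\ast\OO=\EE$, where $\PP$ is the complement of the vanishing locus of $(p,a_1,\ldots,a_n)$. Therefore
\begin{equation}\label{cohomology}
H^i(\M,\EE\otimes\omega^\ast)=H^i(\PP,\omega^\ast)=\begin{cases}A'&i=0\\ A'/(p^\infty,a_1^\infty,\ldots,a_n^\infty)&i=n\\0&\text{otherwise.}\end{cases}
\end{equation}
The group for $i=n$ lies in internal degrees at most $-(|a_1|+\cdots+|a_n|)=-n^2p$.

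The next proof passes from a gap in homotopy groups to the homology of a connective cover, as Mathew does for $\tmf$ in \cite{Mat}.

\begin{proof}[Proof of Theorems~\ref{tha} and~\ref{thb} from Theorem~\ref{main}]
Choose $R$ as in Theorem~\ref{main} and define $\eo=\tau_{\geq0}R$, which is an $\E_1$-ring. For a spectrum $Y$ with even $\BP$-homology, write $\FF_Y$ for the pullback of $\BP_\ast Y$ to $\N$. As $E_\ast R$ is flat, the Adams $E_2$-page of $R\otimes Y$ is $H^\ast(\M,\FF_Y\otimes\omega^\ast)$. The edge map gives a homomorphism
\[\epsilon_Y\colon\pi_\ast(\eo\otimes Y)\to H^0(\M,\FF_Y\otimes\omega^\ast)\]
which is natural and lax monoidal in $Y$.

The $\BP$-homology of the cone of $\alpha_1$ is the subcomodule of $\BP_\ast\BP$ spanned by $1$ and $t_1$. Its pullback to $\N$ is the bundle of polynomials of degree at most one, so $\FF_X\simeq\EE$. By (\ref{cohomology}), the nonnegative homotopy groups of $R\otimes X$ are given by $A'$. Part 2 of Theorem~\ref{main} shows that $\tau_{<0}R\otimes X$ is concentrated in negative degrees, as $X$ has dimension $2n^2$. Hence $\eo\otimes X$ is the connective cover of $R\otimes X$, and $\epsilon_X$ is an isomorphism. This gives part 3 of Theorem~\ref{thb}.

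Now let $Z$ be a finite complex with even cells. By induction on the cells, $\pi_\ast(\eo\otimes X\otimes Z)$ is even and $H^1(\M,\EE\otimes\FF_Z\otimes\omega^\ast)=0$. The source and target of $\epsilon_{X\otimes Z}$ therefore both turn cell attachments into short exact sequences, so this map is an isomorphism. Passing to the colimit, $\epsilon_{X\otimes\BP}$ is an isomorphism, and so is its retract $\epsilon_\BP$. The sheaf $\FF_\BP$ is a filtered union of vector bundles, and the complement of $\M$ in the regular stack $\N$ has codimension $p$. We obtain isomorphisms of comodule algebras
\[\BP_\ast\eo\xrightarrow{\ \epsilon_\BP\ }H^0(\M,\FF_\BP\otimes\omega^\ast)\xleftarrow{\ \simeq\ }H^0(\N,\FF_\BP\otimes\omega^\ast)=B.\]
Thus $\eo$ is a model, and $\eo\to R$ is an $E$-localisation.

Let $\eo'$ be any model. Its $E$-localisation $R'$ is an $\E_1$-ring as in Theorem~\ref{main}, so $R'\simeq R$. Under the isomorphism $\epsilon_\BP$ for $R'$, the $\E_1$-map $\eo'\to\tau_{\geq0}R'$ induces the restriction isomorphism $B\to H^0(\M,\FF_\BP\otimes\omega^\ast)$ on $\BP$-homology. Both spectra are connective and $p$-local, so $\eo'\simeq\tau_{\geq0}R'\simeq\eo$. This proves Theorem~\ref{tha}.

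Part 1 of Theorem~\ref{thb} holds because $[\eo\otimes\eo,\eo]=[\eo\otimes\eo,R]$ and $R$ is homotopy commutative. Part 2 holds because $L_{K(n)}\eo\simeq L_{K(n)}R$. For part 4, let $V$ be a finite complex of type $n+1$. Then $R\otimes V=0$, so $\eo\otimes V\simeq\Sigma^{-1}\tau_{<0}R\otimes V$ is bounded above. As $\eo$ is connective of finite type, $\pi_\ast(\eo\otimes V)$ is finite. Hence the $p$-completion of $\eo$ is fp of type at most $n$ by \cite[\S3]{MR}, and the type is exactly $n$ because $L_{K(n)}\eo\neq0$.
\end{proof}

\begin{remark}
The product in Theorem~\ref{main} has more than one factor. By B\'ezout's theorem, $q^{-1}(\M_n)$ has degree $n^{-2}\prod_{i=1}^{n-1}(p^i-1)/(ni)$ in the weighted projective stack $\PP_{\F_p}$, whereas $q^{-1}(\xi_0)$ has degree $n^{-2}$. The extra factors are thus forced by the formal group (\ref{log}).
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

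\section{Ext-groups away from one point}\label{bound}
The goal of this section is to show that the infinite cohomological dimension of $\M$ is carried entirely by $\xi_0$. Since $1,\ldots,p-1$ are invertible, there is an exact sequence of vector bundles
\begin{equation}\label{periodic}
0\to\OO\to\EE\xrightarrow{d/dx}\EE\otimes\omega^{-n}\to\omega^{-np}\to0,
\end{equation}
whose last map extracts the coefficient of $x^{p-1}$. Write $b\in H^2(\M,\omega^{np})$ for its Yoneda class.

Each derivative $f^{(j)}(x)$ is invariant under translation, so it defines a global section of a twist of the sheaf of algebras $\EE$. Let $c_0=p$ be the coefficient of $x^{p-1}$ in $f'$. For $1\leq i\leq p-2$, let $c_i$ be the coefficient of $x^{p-1}$ in the remainder of $(f^{(p-1-i)})^{p-1}$ on division by $f$. The $c_i$ are global sections of powers of $\omega$, and they lift along the last map of (\ref{periodic}). Hence
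\begin{equation}\label{kill}
c_ib=0\qquad\text{for }0\leq i\leq p-2.
\end{equation}
For $i\geq1$, the polynomial $f^{(p-1-i)}$ is linear modulo $(p,a_1,\ldots,a_{i-1})$, with leading coefficient $(p-i)!\,a_i$. So $c_i$ is a unit multiple of $a_i^{p-1}$ modulo this ideal. At a common zero of the $c_i$ in $\M$ we therefore have $p=0$ and $f=x^p+a_{p-1}x+a_p$ with $a_{p-1}\neq0$, and all such curves are geometrically isomorphic to $\xi_0$. Writing $\KK$ for the Koszul complex of $c_0,\ldots,c_{p-2}$ on $\M$, we conclude that $\KK$ is acyclic away from $\xi_0$.

The stack $\PP$ is covered by the $n+1$ opens on which one of $p,a_1,\ldots,a_n$ is invertible. Quasi-coherent sheaves on an intersection of these opens are graded modules over $A'[J^{-1}]$, for a nonempty set $J\subseteq\{p,a_1,\ldots,a_n\}$. We say that a complex $\FF$ on $\M$ has \emph{amplitude at most $d$} if, for every such $J$, the complex of graded $A'[J^{-1}]$-modules given by $q^\ast\FF$ is quasi-isomorphic to a complex of projectives in homological degrees $0,\ldots,d$.

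\begin{prop}\label{vanishing}
Let $\FF$ be a complex on $\M$ of amplitude at most $d$, and let $\GG$ be a quasi-coherent sheaf on $\M$. Suppose that $\KK\otimes\FF$ or $\KK\otimes\GG$ is acyclic. Then
\[\Ext^s_\M(\FF,\GG\otimes\omega^k)=0\qquad\text{for all }s>d+n\text{ and all }k.\]
\end{prop}

\begin{proof}
For a bounded complex of vector bundles $\VV$, put
\[T^s(\VV)=\bigoplus_k\Ext^s_\M(\FF,\GG\otimes\VV\otimes\omega^k).\]
This is a cohomological functor of $\VV$ with values in graded modules over $H^\ast(\M,\omega^\ast)$. By adjunction, $T^s(\EE)$ is a sum of groups $\Ext^s_\PP(q^\ast\FF,q^\ast\GG\otimes\omega^k)$. The \v{C}ech resolution of $q^\ast\GG$ for our cover has length $n$, so $T^s(\EE)=0$ for $s>d+n$. Multiplication by $b$ is the composite of the two connecting maps obtained from (\ref{periodic}). It follows that $b\colon T^s(\OO)\to T^{s+2}(\OO)$ is injective for all $s>d+n$.

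It remains to show that $T^\ast(\OO)[b^{-1}]=0$. Let $\KK_j$ be the Koszul complex of $c_0,\ldots,c_{j-1}$, so that $\KK_0=\OO$ and $\KK_{p-1}=\KK$. As $\KK$ is self-dual up to a shift and a twist, either hypothesis gives $T^\ast(\KK)=0$. Suppose that $T^\ast(\KK_{j+1})[b^{-1}]=0$. Then $c_j$ acts invertibly on $T^\ast(\KK_j)[b^{-1}]$. It also acts as zero by (\ref{kill}), so this module vanishes. Descending induction on $j$ finishes the proof.
\end{proof}

Amplitude can be estimated one point at a time.

\begin{lemma}\label{amplitude}
Let $\FF$ be a complex of countably generated flat quasi-coherent sheaves on $\M$, in nonnegative homological degrees. If the fibre of $\FF$ at every field-valued point has no homology above degree $d\geq0$, then $\FF$ has amplitude at most $d+1$.
\end{lemma}

\begin{proof}
Put $C=A'[J^{-1}]$, and let $L$ be the complex of $C$-modules given by $q^\ast\FF$. We first show that $H_j(L\otimes N)=0$ for every $j>d$ and every $C$-module $N$. By noetherian induction, filtrations, and filtered colimits, it suffices to treat $N=C/\mathfrak p$, assuming the result for modules supported on primes strictly containing $\mathfrak p$. This case follows from the long exact sequence for the inclusion of $C/\mathfrak p$ into its field of fractions.

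Now resolve $L$ by countably generated graded free modules $P_\bullet$. The cokernel of $P_{d+1}\to P_d$ is flat by the previous paragraph. It is also countably presented, so it has projective dimension at most one by \cite{Jen}. Finally, a graded module which is projective is also projective as a graded module.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The proof of Theorem~\ref{main}}\label{proofsection}
We use the associative form of Goerss--Hopkins obstruction theory. Let $C$ be an $E_\ast$-flat algebra in $E_\ast E$-comodules, and let $I$ be the kernel of its multiplication $C\otimes C\to C$. For a $C$-bimodule $N$ in comodules, write
\[D^{s,t}(C,N)=\Ext^{s,t}_{C\otimes C^{\mathrm{op}}}(I,N),\]
computed in bimodules internal to comodules.

\begin{theorem}[Goerss--Hopkins \cite{GH04,GH05}, Pstr\k{a}gowski--VanKoughnett \cite{PV}]\label{obstruction}\leavevmode
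\begin{enumerate}
\item If $D^{t+2,t}(C,C)=0$ for all $t\geq1$, then there is an $E$-local $\E_1$-ring $R$ with $E_\ast R\simeq C$ as comodule algebras.
\item Given such an $R$, let $R'$ be an $E$-local $\E_1$-ring and let $g\colon C\to E_\ast R'$ be a map of comodule algebras. If $D^{t+1,t}(C,E_\ast R')=0$ for all $t\geq1$, then $g$ is induced by an $\E_1$-map $R\to R'$. If $D^{s,t}(C,E_\ast R')=0$ for all $s$ and all $t\geq1$, then the space of $\E_1$-maps inducing $g$ is contractible.
\end{enumerate}
\end{theorem}

We take $C=E_\ast\otimes_{\BP_\ast}B$, which corresponds to $\phi_\ast\OO_\M$ and is flat by Lemma~\ref{smooth}. As $\phi$ is affine, evenly graded $C$-modules in comodules are the same as quasi-coherent sheaves on $\M$. Let $\Lambda$ be the complex on $\M$ corresponding to the derived tensor product $C\otimes_{C\otimes C}I$. For a quasi-coherent sheaf $\GG$ on $\M$, viewed as a symmetric bimodule, we have
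\begin{equation}\label{adjunction}
D^{s,2k}(C,\phi_\ast\GG)=\Ext^s_\M(\Lambda,\GG\otimes\omega^k),
\end{equation}
and the groups in odd internal degrees vanish. The bar resolution of $I$ represents $\Lambda$ by the Hochschild complex of $C$, with its degree zero term removed and the rest shifted down by one. Its term in degree $j\geq0$ is $\phi^\ast(C^{\otimes(j+1)})$, which is flat, countably generated, and sparse.

The Hochschild complex commutes with base change along $\M_\FG^{\leq n}$. We can therefore find the fibres of $\Lambda$ one chromatic layer at a time.

\paragraph{(Rational layer)}
The fibre of $\phi$ over the additive formal group $\Spec\Q\to\M_\FG$ is $\Spec(A\otimes\Q)/\G_a$. This is an affine space of dimension $n$, as $a_1=0$ is a slice. By the Hochschild--Kostant--Rosenberg theorem, the $j$th homology of the pullback of $\Lambda$ is the vector bundle $\Omega^{j+1}$. So at points of characteristic zero, the fibres of $\Lambda$ have no homology above degree $n-1$.

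\paragraph{(Layers of positive height)}
Let $1\leq h\leq n$, and let $Y_h$ be the fibre of $\phi$ over a formal group of height $h$ over $\overline{\F}_p$. This is an affine scheme. By Lazard's theorem on isomorphisms of formal groups, it is an inverse limit of finite \'etale covers of $\M_h\otimes\overline{\F}_p$, which is smooth of dimension $n-h$ by Lemma~\ref{smooth}. Hochschild homology commutes with filtered colimits and with \'etale base change. The $j$th homology of the pullback of $\Lambda$ to $Y_h$ is therefore $\Omega^{j+1}$, where $\Omega^1$ is locally free of rank $n-h$. So at points of height $h$, the fibres of $\Lambda$ have no homology above degree $n-h-1$. In particular, they are acyclic at points of height $n$.

\paragraph{(Existence and uniqueness)}
By the last two paragraphs and Lemma~\ref{amplitude}, the complex $\Lambda$ has amplitude at most $n$. The homology sheaves of $\KK$ are coherent and supported at $\xi_0$, so they have finite filtrations by sheaves on the residual gerbe of $\xi_0$. As $\Lambda$ is acyclic on that gerbe, $\KK\otimes\Lambda$ is acyclic. Proposition~\ref{vanishing} and (\ref{adjunction}) now give
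\[D^{s,t}(C,C)=0\qquad\text{for }s>2n.\]
By sparsity, these groups also vanish unless $2n$ divides $t$. A positive $t$ divisible by $2n$ satisfies $t+1>2n$, so $D^{t+2,t}(C,C)$ and $D^{t+1,t}(C,C)$ vanish for every $t\geq1$. By Theorem~\ref{obstruction}, the ring $R$ exists. For any other such ring $R'$, the isomorphism $E_\ast R\simeq E_\ast R'$ is induced by an $\E_1$-map, which is an equivalence as both rings are $E$-local.

\paragraph{(The $K(n)$-localisation)}
Let $\xi$ be a point of $\M_n$. The completion of $\M$ at $\xi$ is $[\Spf W/G_\xi]$ for a complete regular local ring $W$ with residue field $\kappa_\xi$. By Lemma~\ref{smooth}, its maximal ideal is generated by $p,v_1,\ldots,v_{n-1}$, so $W$ is the Lubin--Tate ring $\pi_0E_\xi$. We obtain a flat map
\[z_\xi\colon[\Spec W/G_\xi]\to\M.\]

\begin{claim}\label{homologyEO}
The map $z_\xi$ is affine, and $E_\ast(E_\xi^{hG_\xi})$ corresponds to $\phi_\ast z_{\xi\ast}\OO$.
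\end{claim}

\begin{proofclaim}{Proof of Claim~\ref{homologyEO}}
This is the argument of \cite[\S3.1]{HMS}. As $\phi$ is representable, $G_\xi$ acts faithfully on the pair $(\kappa_\xi,F)$. Suppose that an element of $G_\xi$ fixes a field-valued point of $\Spec E_0E_\xi$ lying over a prime $\mathfrak p\subseteq W$. Then it acts trivially on the domain $W/\mathfrak p$ and on the formal group over it. Hence it acts trivially on $(\kappa_\xi,F)$, and is the identity. So $G_\xi$ acts freely on $\Spec E_0E_\xi$, which means that $\phi z_\xi$ is affine. As $\phi$ is affine, so is $z_\xi$. By the affineness theorem of Mathew and Meier \cite[Th.4.1]{MM}, we have $E\otimes E_\xi^{hG_\xi}\simeq(E\otimes E_\xi)^{hG_\xi}$. Freeness of the action shows that the homotopy groups of the latter are the invariants of $E_\ast E_\xi$.
\end{proofclaim}

The map $\Spec W\to\M$ gives a $G_\xi$-invariant map of comodule algebras $g\colon C\to E_\ast E_\xi$. By (\ref{adjunction}), the groups $D^{s,t}(C,E_\ast E_\xi)$ are $\Ext$-groups over $W$ from the pullback of $\Lambda$ to $\pi_tE_\xi$. They all vanish, since $\pi_tE_\xi$ is complete and $\Lambda$ is acyclic at the closed point. This is the rigidity behind the Hopkins--Miller theorem \cite{Rez}. By Theorem~\ref{obstruction}, the $\E_1$-maps $R\to E_\xi$ inducing $g$ form a contractible space. The group $G_\xi$ acts on this space, which therefore has a homotopy fixed point. We obtain an $\E_1$-map $R\to E_\xi^{hG_\xi}$.

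On $E$-homology, the product of these maps corresponds to $\OO_\M\to\prod_\xi z_{\xi\ast}\OO$. This is a map of flat sheaves which is an isomorphism modulo $(p,v_1,\ldots,v_{n-1})$, because $\M_n$ is the disjoint union of its residual gerbes. Hence $R\to\prod_\xi E_\xi^{hG_\xi}$ is a $K(n)$-equivalence. Its target is $K(n)$-local, which proves part 1.

\paragraph{(Comparison with $\EO$)}
Write $z=z_{\xi_0}$, and let $Q$ be the cofibre of the $\E_1$-map $R\to\EO$. As $z$ is flat and $\M$ is integral, there is a short exact sequence
\begin{equation}\label{quotient}
0\to\OO\to z_\ast\OO\to\QQ\to0,
\end{equation}
and $E_\ast Q$ corresponds to $\phi_\ast\QQ$. The sheaf $\QQ$ is sparse, since $\mu_n\subseteq G$ acts trivially on $W$. The flat map $z$ is an isomorphism over every infinitesimal neighbourhood of $\xi_0$. Hence $\KK\to\KK\otimes z_\ast\OO$ is a quasi-isomorphism, and $\KK\otimes\QQ$ is acyclic. Proposition~\ref{vanishing}, with $\FF=\OO$ and $d=0$, gives
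\begin{equation}\label{Qbound}
H^s(\M,\QQ\otimes\omega^k)=0\qquad\text{for }s>n.
\end{equation}

\paragraph{(The gap)}
We need the calculation by Hopkins and Miller of the homotopy fixed point spectral sequence for $\EO$; see \cite[Pr.2.7 \& Lm.2.8]{HMS} and \cite[\S2]{Nav}.\footnote{These references use the Honda formal group. Ours becomes isomorphic to it over $\overline{\F}_p$. After extending scalars to the Witt vectors of $\overline{\F}_p$, both spectral sequences become the one for $C_p\rtimes C_{n^2}$, so the statements we use are unaffected.} Modulo transfers, which are permanent cycles on the zero line, its $E_2$-page $H^s(G,\pi_tE_{\xi_0})$ is
\[\F_p[\alpha,\beta,\Delta^{\pm1}]/(\alpha^2),\qquad|\alpha|=(1,2n),\quad|\beta|=(2,2pn),\quad|\Delta|=(0,2pn^2),\]
in bidegrees $(s,t)$. Up to units, the differentials are generated by
\[d_{2n+1}(\Delta)=\alpha\beta^n\qquad\text{and}\qquad d_{2n^2+1}(\alpha\Delta^n)=\beta^{n^2+1}.\]

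\begin{claim}\label{window}
Let $-2n^2\leq t\leq0$. Then:
\begin{enumerate}
\item The edge map $\pi_t\EO\to H^0(G,\pi_tE_{\xi_0})$ is surjective, and it is bijective if $t<0$;
\item The group $H^s(G,\pi_tE_{\xi_0})$ vanishes for $0<s\leq n$; and
\item For even $t$, the group $H^s(\M,\omega^{t/2})$ vanishes for $0<s\leq n+1$, and also for $s=0$ if $t<0$.
\end{enumerate}
\end{claim}

\begin{proofclaim}{Proof of Claim~\ref{window}}
Differentials leave the zero line only in degrees which are nonzero multiples of $2pn^2$, which gives surjectivity in part 1. The classes of positive filtration which survive are
\[\beta^j\Delta^{pl}\quad(1\leq j\leq n^2)\qquad\text{and}\qquad\alpha\beta^j\Delta^l\quad(0\leq j<n,\ l\not\equiv-1\bmod p).\]
A class of the first kind in a negative stem has $l\leq-1$, so its stem is at most $n^2(2pn-2)-2p^2n^2=-2n^2(p+1)$. A class of the second kind in a negative stem has $l\leq-2$, so its stem is less than $-2pn^2$. This proves part 1.

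A monomial in $\alpha$ and $\beta$ with $0<s\leq n$ has internal degree in the interval $(0,pn^2]$. After multiplying by a power of $\Delta$, its internal degree is either positive or at most $-pn^2$. This proves part 2.

For part 3, splice twists of (\ref{periodic}) into a resolution
\[0\to\OO\to\EE\to\EE\otimes\omega^{-n}\to\EE\otimes\omega^{-np}\to\EE\otimes\omega^{-np-n}\to\cdots\]
and use (\ref{cohomology}). The group $H^0$ of the $s$th term contributes to $H^s(\M,\omega^{t/2})$ only when $t\geq2ns$. The groups $H^n$ contribute in degrees $s\leq n+1$ only through the first two terms, and then $t\leq2n-n^2p<-2n^2$.
\end{proofclaim}

Combine parts 2 and 3 with (\ref{Qbound}) and the long exact sequence of (\ref{quotient}). For even $t$ with $-2n^2\leq t\leq0$, we find that $\QQ\otimes\omega^{t/2}$ has no higher cohomology, and that
\[H^0(G,\pi_tE_{\xi_0})\to H^0(\M,\QQ\otimes\omega^{t/2})\]
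is surjective, and bijective if $t<0$.

The Adams $E_2$-page of $Q$ is concentrated in bidegrees with $s\leq n$ and $2n\mid t$, so there are no differentials. A nonzero class in a stem $i$ with $-2n^2\leq i\leq0$ has $-2n^2\leq t\leq n$, hence $t\leq0$, and therefore lies on the zero line. Together with part 1 of Claim~\ref{window}, this shows that $\pi_i\EO\to\pi_iQ$ is bijective for $-2n^2\leq i<0$ and surjective for $i=0$. The long exact sequence of $R\to\EO\to Q$ now proves part 2 of Theorem~\ref{main}.

\paragraph{(Commutativity)}
The Adams $E_2$-page for maps from $R\otimes R$ to $Q$ consists of the groups
\[\Ext^s_\M(\phi^\ast(C\otimes C),\QQ\otimes\omega^{t/2}).\]
The first argument is a countably generated flat sheaf, so it has amplitude at most $1$ by Lemma~\ref{amplitude}. By Proposition~\ref{vanishing} and sparsity, these groups vanish unless $s\leq n+1$ and $2n\mid t$. If $t-s=1$ and $2n\mid t$, then $s\geq2n-1>n+1$. Hence $[\Sigma R\otimes R,Q]=0$, and the map
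\[[R\otimes R,R]\to[R\otimes R,\EO]\]
is injective. As $R\to\EO$ is a ring map and $\EO$ is an $\E_\infty$-ring, the multiplication of $R$ and its opposite have the same image. They are therefore homotopic, which proves part 3. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Smoothness of the height strata}\label{strata}
It remains to prove Lemma~\ref{smooth}. Near a smooth curve, the lemma expresses that the family (\ref{curve}) is versal for a $p$-divisible group. Near a singular curve we have no such $p$-divisible group, and we look instead at the deformations which preserve the multiplicities of the roots of $f$. These already move $v_1,\ldots,v_{h-1}$ independently. The calculation is an integral form of the classical one for Lauricella periods; compare \cite[\S3]{DM}.

\begin{proof}[Proof of Lemma~\ref{smooth}]
Fix integers $e_1,\ldots,e_m$ with $0<e_i<n$ and $\sum e_i=p$. Let $S$ be the spectrum of the $p$-completion of $\Z[x_1,\ldots,x_m][(x_i-x_j)^{-1}:i\neq j]$, and map it to $\Spec A$ by the polynomial $f=\prod(x-x_i)^{e_i}$.

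\begin{claim}\label{versal}
Over $S$, the formal group $F$ is the formal part of a one-dimensional $p$-divisible group $\G$ of height $m-1$, whose Kodaira--Spencer map is surjective.
\end{claim}

\begin{proofclaim}{Proof of Claim~\ref{versal}}
Let $\widetilde C$ be the normalisation of the curve $y^n=f(x)$ over $S$. It is a tame $\mu_n$-cover of $\mathbf P^1_S$ branched along disjoint sections, so it is smooth and projective. The cover is totally ramified at infinity, where $u$ is a local coordinate. The group ring $\Z_p[\mu_n]$ is a product of copies of $\Z_p$, so it splits the de Rham cohomology of $\widetilde C$ and the $p$-divisible group of its Jacobian. Let $H$ and $\G$ be the summands corresponding to the character of $\eta=dx/y$.

Put $w_i=e_i/n$ and $D=\sum[x_i]$. We have $0<w_i<1$ and $1<p/n<2$. Comparing orders of vanishing at the branch points, we see that the corresponding summand of the de Rham complex, pushed forward to $\mathbf P^1_S$, is
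\[y^{-1}\OO(\infty-D)\xrightarrow{d}y^{-1}\Omega^1(2\infty).\]
The second term is the trivial line bundle generated by $\eta$, so $\eta$ spans the Hodge filtration of $H$. This complex includes into
\[y^{-1}\OO(\infty)\xrightarrow{d}y^{-1}\Omega^1(2\infty+D).\]
The quotient is acyclic, as its differential at $x_i$ is multiplication by the unit $-w_i$. The terms of the larger complex have no higher cohomology. Hence $H$ is generated by $\eta$ and the forms $\eta_i=\eta/(x-x_i)$, subject to the two relations
\[d(1/y)=-\sum_iw_i\eta_i=0,\qquad d(x/y)=-\frac1n\eta-\sum_iw_ix_i\eta_i=0.\]
So $H$ is free of rank $m-1$ and is generated by the $\eta_i$, and $\G$ has dimension one and height $m-1$. The Gauss--Manin connection satisfies $\nabla_{\partial/\partial x_i}\eta=w_i\eta_i$, so the Kodaira--Spencer map is surjective.

Finally, the Abel--Jacobi map followed by projection sends the formal neighbourhood of infinity to the formal group of $\G$. It pulls a generating invariant differential back to $\eta$, which does not vanish at infinity, so it is an isomorphism of formal schemes. The resulting group law in the coordinate $u$ has logarithm (\ref{log}). As $S$ is $p$-torsion free, this group law is $F$.
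\end{proofclaim}

Now let $f$ be an $\overline{\F}_p$-point of $\Spec A$. There are three cases.
\begin{enumerate}
\item Suppose $f$ has a root of multiplicity $p$, or equivalently that $a_1=\cdots=a_n=0$. After a translation we have $f=x^p$, so $F$ is additive by (\ref{log}).
\item Suppose $f=(x-x_1)^n(x-x_2)$ with $x_1\neq x_2$. Then $v_1=a_1=x_1-x_2$ is nonzero, so $F$ has height one.
\item Otherwise $f$ is the image of a point of one of the schemes $S$. By Claim~\ref{versal}, the height $h$ of $F$ satisfies $h\leq m-1\leq n$. By Grothendieck--Messing theory \cite{Mes}, the map from $S\otimes\overline{\F}_p$ to the deformation space of $\G$ is surjective on tangent spaces at this point. Over $\overline{\F}_p$, the group $\G$ is the product of its formal and \'etale parts, so every deformation of the formal part extends to one of $\G$. The map to the Lubin--Tate space of $F$ is therefore also surjective on tangent spaces. Hence $v_1,\ldots,v_{h-1}$ have linearly independent differentials on $S\otimes\overline{\F}_p$ at this point. It follows that their differentials on $\Spec A\otimes\overline{\F}_p$ are linearly independent at $f$.
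\end{enumerate}
These cases identify $\M$ with the complement of the vanishing locus of $(p,a_1,\ldots,a_n)$. They also show that at every closed point of height $h\leq n$, the sequence $p,v_1,\ldots,v_{h-1}$ is part of a regular system of parameters of $A$, while $v_h$ is a unit. Landweber's criterion then shows that $\phi$ is flat on $\M$. Moreover, the preimage of $\M_h$ in $\Spec A$ is smooth over $\F_p$ of dimension $p-(h-1)$, so $\M_h$ is smooth of dimension $p-h-1=n-h$.

An infinitesimal automorphism of $f$ in characteristic $p$ is a pair $(\rho,\sigma)$ with $(\sigma x+\rho)f'=p\sigma f=0$. On $\M$ we have $f'\neq0$, so there are no nonzero such pairs, and $\M_h$ is a Deligne--Mumford stack.

Lastly, let $h$ be the height at $\xi_0$. The automorphisms $\mu_{n^2}$ act faithfully on the Lie algebra of $F$, so $n^2$ divides $p^h-1$. As $p^h=(1+n)^h\equiv1+hn$ modulo $n^2$, we see that $n$ divides $h$. Since $h\leq n$, we conclude that $h=n$.
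\end{proof}

\begin{remark}\label{limits}
The restriction to $\E_1$-rings enters through the amplitude of $\Lambda$. For $\E_m$-rings with $m\geq2$, the Hochschild complex is replaced by its higher analogue. This is still acyclic at $\xi_0$, but on the lower layers the forms of degree $j$ move to homological degree $m(j-1)$, and for even $m$ they are replaced by an unbounded divided power algebra. The bound from Proposition~\ref{vanishing} then no longer fits inside the range given by sparsity. Any further multiplicative structure on $\eo_{p-1}$ must therefore come from a study of the obstructions themselves. By Theorem~\ref{tha}, any such structure would refine the $\E_1$-ring constructed here.
\end{remark}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{HMS17}

\bibitem[Beh14]{Beh} M.~Behrens. The construction of tmf. In \emph{Topological modular forms}, Math. Surveys Monogr. 201. Amer. Math. Soc., 2014.

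\bibitem[BH11]{BH} M.~Behrens and M.~J. Hopkins. Higher real $K$-theories and topological automorphic forms. \emph{J. Topol.} 4, 2011.

\bibitem[Bou85]{Bou} A.~K. Bousfield. On the homotopy theory of $K$-local spectra at an odd prime. \emph{Amer. J. Math.} 107, 1985.

\bibitem[Car26]{Car} C.~Carrick. On the Adams spectral sequence of $eo_2(C_4)$. arXiv:2611.16531, 2026.

\bibitem[Dav21]{Dav} J.~M. Davies. Elliptic cohomology is unique up to homotopy. arXiv preprint, June 2021.

\bibitem[DM86]{DM} P.~Deligne and G.~D. Mostow. Monodromy of hypergeometric functions and non-lattice integral monodromy. \emph{Publ. Math. IH\'ES} 63, 1986.

\bibitem[GH04]{GH04} P.~G. Goerss and M.~J. Hopkins. Moduli spaces of commutative ring spectra. In \emph{Structured ring spectra}, London Math. Soc. Lecture Note Ser. 315, 2004.

\bibitem[GH05]{GH05} P.~G. Goerss and M.~J. Hopkins. Moduli problems for structured ring spectra. Preprint, 2005.

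\bibitem[GM00]{GM} V.~Gorbounov and M.~Mahowald. Formal completion of the Jacobians of plane curves and higher real $K$-theories. \emph{J. Pure Appl. Algebra} 145, 2000.

\bibitem[Hil07]{Hil07} M.~A. Hill. The 3-local tmf-homology of $B\Sigma_3$. \emph{Proc. Amer. Math. Soc.} 135, 2007. Section numbers refer to arXiv:math/0511649.

\bibitem[Hil08]{Hil08} M.~A. Hill. The 5-local homotopy of $eo_4$. \emph{Algebr. Geom. Topol.} 8, 2008. arXiv:0809.0502.

\bibitem[HMS17]{HMS} D.~Heard, A.~Mathew, and V.~Stojanoska. Picard groups of higher real $K$-theory spectra at height $p-1$. \emph{Compos. Math.} 153, 2017. arXiv:1511.08064.

\bibitem[Jen66]{Jen} C.~U. Jensen. On homological dimensions of rings with countably generated ideals. \emph{Math. Scand.} 18, 1966.

\bibitem[Mat16]{Mat} A.~Mathew. The homology of tmf. \emph{Homology Homotopy Appl.} 18, 2016.

\bibitem[Mes72]{Mes} W.~Messing. \emph{The crystals associated to Barsotti--Tate groups}. Lecture Notes in Math. 264. Springer, 1972.

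\bibitem[MM15]{MM} A.~Mathew and L.~Meier. Affineness and chromatic homotopy theory. \emph{J. Topol.} 8, 2015.

\bibitem[MR99]{MR} M.~Mahowald and C.~Rezk. Brown--Comenetz duality and the Adams spectral sequence. \emph{Amer. J. Math.} 121, 1999.

\bibitem[Nau07]{Nau} N.~Naumann. The stack of formal groups in stable homotopy theory. \emph{Adv. Math.} 215, 2007.

\bibitem[Nav10]{Nav} L.~S. Nave. The Smith--Toda complex $V((p+1)/2)$ does not exist. \emph{Ann. of Math.} 171, 2010.

\bibitem[Pst21]{Pst} P.~Pstr\k{a}gowski. Chromatic homotopy theory is algebraic when $p>n^2+n+1$. \emph{Adv. Math.} 391, 2021.

\bibitem[PV22]{PV} P.~Pstr\k{a}gowski and P.~VanKoughnett. Abstract Goerss--Hopkins theory. \emph{Adv. Math.} 395, 2022. arXiv:1904.08881.

\bibitem[Ray25]{Ray} R.~Ray. Tiny and unique: the Lubin--Tate action at height $p-1$ from the minimal curve with its symmetries. arXiv:2509.23428, 2025.

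\bibitem[Rez98]{Rez} C.~Rezk. Notes on the Hopkins--Miller theorem. In \emph{Homotopy theory via algebraic geometry and group representations}, Contemp. Math. 220, 1998.

\bibitem[Ric06]{Ric} B.~Richter. A lower bound for coherences on the Brown--Peterson spectrum. \emph{Algebr. Geom. Topol.} 6, 2006.

\end{thebibliography}

\end{document}
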